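# Polynomial-time algorithms for Fuchsian groups and closed hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that takes any finite set of matrices generating a Fuchsian group, certifies that the group is discrete, and solves its membership problem. The running time is polynomial in the number of generators and in the logarithms of their entries and of a discreteness parameter. For an arbitrary closed hyperbolic surface we deduce polynomial-time algorithms for Dirichlet domains, Delaunay triangulations, the systole and the isometry problem. The previous bounds for the first three were exponential in the genus. For rational input, the systole is computed in polynomial time on a Turing machine.

## 1. Introduction

### Previous work

Ebbens, Iordanov, Teillaud and Vegter [EITV] computed the systole and Delaunay triangulations of the generalized Bolza surfaces. They asked for an extension to arbitrary hyperbolic surfaces. They noted that no efficient algorithm was known to compute or approximate the systole, and that it was unclear how many translates of a point must be examined.

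The best bounds I know for an arbitrary closed surface of genus $g$ are the following, all on a real RAM.

* The flip algorithm reaches a Delaunay triangulation of $n$ points after $O(\Delta^{6g-4}n^2)$ flips. Here $\Delta$ is the diameter of the input triangulation, and the constant depends on the surface [DST].
* A Dirichlet domain can be computed from a fundamental polygon of perimeter $P$ in time $O((g^2P)^{6g-4})$ [DKPT].
* Given a Dirichlet domain, the systole can be computed in time $O(g\,2^{48g})$. It takes polynomial time once a suitable net is known, but the bound for constructing the net grows like $e^{40g^2}$ [DDLPT].

The recent extension of Bowyer's algorithm to all closed surfaces [DPP], and the distance and diameter algorithms of [DGP], start from such a domain and net. Dubois [Du] has a polynomial Delaunay algorithm for piecewise *flat* surfaces.

For two-generator subgroups of $\mathrm{PSL}_2(\mathbb R)$, discreteness is decided by the Gilman–Maskit algorithm [GM], which Jiang [Ji] proved polynomial. For more generators there are algorithms of Riley [Ri] and Markowitz [Ma], and Voight's algorithm for Dirichlet domains [Vo]. To my knowledge, none of these three has a bound polynomial in the size of the input. Lohrey [Lo] proved such a bound for membership in subgroups of $\mathrm{GL}_2(\mathbb Z)$.

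### Results

Let $\mathbb H$ be the upper half-plane, with base point $o=\sqrt{-1}$. The input is a list $a_1,\dots,a_k\in \mathrm{PSL}_2(\mathbb R)$ generating a group $\Gamma$. No polygon or presentation is given.

Let $L\ge1$ bound the distances $d(o,a_so)$. Since $2\cosh d(o,ao)=\|a\|^2$ for the Frobenius norm, $L$ is about twice the logarithm of the largest entry. For the side pairings of a polygon of perimeter $P$ containing $o$, one can take $L=P$.

Call $\Gamma$ **$\delta$-discrete** if $\|\gamma\pm I\|\ge\delta$ for all $\gamma\ne1$ in $\Gamma$, and all its elliptic elements have order at most $1/\delta$. Every finitely generated discrete group is $\delta$-discrete for some $\delta>0$, since it has finitely many elliptic conjugacy classes.

Theorems A and B use the real RAM with arithmetic, square roots and comparisons. All polynomials are absolute; in particular, their degrees do not depend on the genus. Group elements are returned with straight-line programs in the $a_s$, that is, sequences of products and inversions that compute them.

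**Theorem A.** *There are a constant $r>0$ and an algorithm with the following properties. Its input is $a_1,\dots,a_k$ together with points $y_1,\dots,y_n$ within distance $L$ of $o$.*

1. *It accepts if and only if $\Gamma$ is discrete. If $\Gamma$ is $\delta$-discrete, it accepts in time $\operatorname{poly}(k,n,L,\log(1/\delta))$. It is not given $\delta$.*
2. *On accepting, it returns sets $A(y_i,y_j)\subset\Gamma$ that contain every $\gamma\in\Gamma$ with $d(y_i,\gamma y_j)\le r$. Each is empty or a coset of a cyclic or infinite dihedral subgroup.*
3. *Within the same time bound, one can decide whether a given $f$ with $d(o,fo)\le L$ belongs to $\Gamma$, and if so express it in the generators.*

Torsion, cusps and infinite covolume are allowed. With a time limit, the algorithm distinguishes $\delta$-discrete groups from non-discrete groups in polynomial time. Some dependence on $\delta$ is unavoidable: the rotations about $o$ of finite order do not form a semialgebraic set.

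For closed surfaces $\delta$ disappears. Call $\Gamma$ a **surface group** if it is discrete, torsion-free and cocompact.

**Theorem B.** *One can decide in time $\operatorname{poly}(k,L)$ whether $\Gamma$ is a surface group. If it is, let $S=\Gamma\backslash\mathbb H$.*

1. *The Voronoi diagram and a Delaunay triangulation of any $n$ points of $S$, given by lifts within distance $L$ of $o$, can be computed in time $\operatorname{poly}(k,n,L)$. For $n=1$ this gives the Dirichlet domain with its side pairings.*
2. *The systole of $S$, and an element realizing it, can be computed in time $\operatorname{poly}(k,L)$.*
3. *Given a second surface $S'$ with the same bounds $k,L$, all isometries $S\to S'$ can be listed in time $\operatorname{poly}(k,L)$. This decides whether $S$ and $S'$ are isometric, and computes $\operatorname{Isom}(S)$.*

Triangulations may have loops and multiple edges, as in [DST].

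**Theorem C.** *Suppose $a_1,\dots,a_k$ have rational entries and generate a surface group. In time polynomial in the input length and $p$, a Turing machine can compute the systole to within $2^{-p}$. It can also compute a list of straight-line programs that includes all side pairings of the Dirichlet domain centred at $o$.*

### Method

Flip and reduction algorithms improve a triangulation or a generating set by steps that may be very small. We instead fix polynomially many points along the segments $[o,a_so]$, and record the group elements known to bring one of these points close to another. By the Margulis lemma, each pair of points needs only one coset of an elementary group. So the record can change only polynomially often.

The main task is to find a missing element whenever there is one. From the record we build a graph that is locally planar. We show that either one of its face boundaries reveals a missing element, or the graph is embedded and the record is complete.

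The closure rules are in the spirit of Stallings foldings [St], and the graph is a local version of the Gabriel graph [GS]. The embedding argument is related to Poincaré's polygon theorem. Markowitz [Ma] also detects non-embedding along face boundaries, in a Cayley graph. Subdivision of long edges appears in [Du], and nets are used for the systole in [DDLPT].

## 2. Elementary groups

Throughout, $b\ge2$ bounds $k,n,L$ and $\log(1/\delta)$. Statements about running time assume that $\Gamma$ is $\delta$-discrete. Statements about correctness in Sections 2–4 do not.

Distinct $\gamma,\gamma'\in\Gamma$ satisfy $\|\gamma\pm\gamma'\|\ge\delta/\|\gamma\|$ when $\Gamma$ is $\delta$-discrete. Packing in $\mathbb R^4$ then gives
$$\#\{\gamma\in\Gamma: d(o,\gamma o)\le B\}\le e^{O(b+B)}.\tag{1}$$

A group is **elementary** if it is discrete and is cyclic or infinite dihedral. We use the Margulis lemma in the following form ([BP, Chapter D], with [Ka, §2.4]).

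> There is $\mu\in(0,1)$ such that, for every discrete $\Gamma<\mathrm{PSL}_2(\mathbb R)$ and every $x\in\mathbb H$, the elements of $\Gamma$ moving $x$ by at most $\mu$ generate an elementary group.

The **normal form** of an elementary group is $C$ or $C\cup C\sigma$, where $C=\langle c\rangle$ and $\sigma$ is an involution. If $C$ has finite order $q>1$, we require $c$ to be a rotation by $2\pi/q$, and call its fixed point the **centre** of $C$.

For $C\ne1$, define a coordinate $\tau$ on $\mathbb H$ as follows:

* if $c$ is hyperbolic, the position of the projection to its axis;
* if $c$ is parabolic, the real part, after moving its fixed point to $\infty$;
* if $c$ is elliptic, the polar angle about the centre.

Normalize so that $\tau(cx)=\tau(x)+1$. In the elliptic case $\tau$ takes values in $\mathbb R/q\mathbb Z$, and $|\cdot|$ denotes distance to $0$. For fixed $x,y$, the distance formulas in Fermi, horocyclic and polar coordinates show that
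$$d(x,c^my)\ \text{ is a strictly increasing function of }\ |\tau(c^my)-\tau(x)|.\tag{2}$$
The only exception is when $x$ or $y$ is the centre, and then the distance is constant.

**Lemma 1.** *There is a procedure that, given at most three isometries, either returns a normal form of the group they generate or returns nothing. If they lie in $\Gamma$, move $o$ by at most $B$, and generate an elementary group, it succeeds in time $\operatorname{poly}(b+B)$.*

*Proof.* Discard identity elements. Suppose first that the remaining elements commute. After conjugation they are all dilations $z\mapsto e^tz$, all translations $z\mapsto z+t$, or all rotations about $o$ by angles $t$. The parameters $t$ can be added, subtracted and compared using arithmetic on matrices, keeping count of full turns for rotations.

Run Euclid's algorithm on the parameters, including $2\pi$ in the elliptic case. Find each quotient by doubling and binary search. If the algorithm stops, it yields $c$.

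Under the hypotheses, every input is $c^m$ with $|m|\le e^{O(b+B)}$. In the elliptic case this follows from $q\le1/\delta$. Otherwise $c,\dots,c^{|m|}$ all move $o$ by at most $B$, by (2), and (1) applies. So the running time is polynomial.

If the elements do not commute, choose an involution $\sigma$ among them, and replace each other involution $\sigma'$ by $\sigma\sigma'$. Check that the elements other than $\sigma$ now commute and are inverted by $\sigma$, and treat them as above. These steps succeed when the group is infinite dihedral. ∎

A coset may contain exponentially many elements that move $y$ close to $x$. A bounded number of them will be enough for us. The **window** of $C\gamma$ for $(x,y)$ is
$$W(C\gamma;x,y)=\{\alpha\in C\gamma:\ |\tau(\alpha y)-\tau(x)|\le2\}.$$
If $C=1$, or if $x$ or $\gamma y$ is the centre, use $\{\gamma,c\gamma,c^2\gamma\}$ instead. A window has at most five elements. A coset of a dihedral group is a union of two cosets of $C$, and its window is the union of their windows.

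Suppose $x,y,co,\gamma o$ are within distance $B$ of $o$. Then the window can be found in time $\operatorname{poly}(b+B)$ by doubling and binary search on the exponent of $c$. As in Lemma 1, this exponent is at most $e^{O(b+B)}$.

**Lemma 2.** *Let $W=W(C\gamma;x,y)$.*

1. *For every $s\ge0$, either $W$ contains all $\alpha\in C\gamma$ with $d(x,\alpha y)\le s$, or it contains three distinct such elements of the form $\alpha,c\alpha,c^2\alpha$.*
2. *Let $\alpha\in C\gamma$ and $z\in\mathbb H$. Suppose that $x$ is a closest point of $Cx$ to $z$, that $\alpha y$ is a closest point of $C\alpha y$ to $z$, and that none of $x,\alpha y,z$ is the centre. Then $\alpha\in W$.*

*Proof.* If an element outside $W$ satisfies the inequality in part 1, then all elements of $W$ do, by (2). A window that is not the whole coset has at least three consecutive elements. For part 2, we may assume $C\ne1$. Then (2) puts both $\tau(x)$ and $\tau(\alpha y)$ within $1/2$ of $\tau(z)$. ∎

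## 3. The algorithm

Fix $r>0$ with $160r\le\mu$, and put $R=20r$. Some inequalities below have slack, which is used in Section 6.

### 3.1 The table

Choose points $x_1=o,x_2,\dots,x_N$ within distance $L+1$ of $o$, with $N=O((k+n)L)$, so that:

* they include the $y_i$, and joining pairs at distance at most $r$ gives a connected graph;
* for each $s$, some $x_{i(s)}$ is within distance $r$ of $a_so$;
* each belongs to a non-collinear triple of these points with pairwise distances at most $r$.

To do this, subdivide the segments from $o$ to the points $a_so$ and $y_i$, and add two points near each subdivision point.

Let $V=\Gamma\times\{1,\dots,N\}$. The **vertex** $(\alpha,i)\in V$ has **position** $\alpha x_i$, and distances between vertices are distances between their positions. Distinct vertices may have the same position. The group $\Gamma$ acts freely on $V$ by left multiplication.

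The algorithm maintains a **table**. For each $i$ it holds an elementary group $H_i\le\Gamma$ in normal form. For each pair $(i,j)$ it holds a set $T_{ij}\subset\Gamma$, which is either empty or a coset $H_it_{ij}$. We maintain two invariants:
$$H_i\text{ is generated by elements moving }x_i\text{ by at most }8R;\qquad d(x_i,t_{ij}x_j)\le2R.\tag{3}$$

Say that $u=(\alpha,i)$ **knows** $v=(\beta,j)$ if $d(u,v)\le R$ and $\alpha^{-1}\beta\in T_{ij}$. This relation is $\Gamma$-invariant. Each vertex knows finitely many vertices, because the $H_i$ are discrete.

To **insert** at $(i,j)$ an element $\gamma\in\Gamma$ with $d(x_i,\gamma x_j)\le2R$, proceed as follows. If $T_{ij}$ is empty, set $t_{ij}=\gamma$. Otherwise add $\gamma t_{ij}^{-1}$ to the generators of $H_i$, using Lemma 1. This element moves $x_i$ by at most $4R$. In both cases $\gamma\in T_{ij}$ afterwards.

Start with all $H_i$ trivial and all $T_{ij}$ empty. Insert $1$ at $(i,j)$ whenever $d(x_i,x_j)\le r$. For these pairs, including $i=j$, we then always have $T_{ij}=H_i$. Next insert $a_s$ at $(i(s),1)$ for every $s$. Since the $a_s$ generate $\Gamma$,
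$$V\text{ is connected by known pairs at distance at most }r.\tag{4}$$

Let $A$ be a coset of an elementary group. A **core** of $A$ at $(i,j)$ is a subset of $W(A;x_i,x_j)$ that contains all window elements with $d(x_i,\alpha x_j)\le R$ and none with $d(x_i,\alpha x_j)>2R$. Any coset containing $\alpha$ and $c\alpha$ contains $C\alpha$. So Lemma 2(1) gives:

> **Core property.** Let $X$ be empty or a coset of any subgroup. If $X$ contains a core of $A$ at $(i,j)$, then it contains every $\alpha\in A$ with $d(x_i,\alpha x_j)\le R$.

The first two rules of the algorithm are these.

**(S)** If $T_{ij}\neq\emptyset$, insert $\gamma^{-1}$ at $(j,i)$ for each $\gamma$ in a core of $T_{ij}$ at $(i,j)$.

**(T)** If $T_{ij},T_{jl}\ne\emptyset$, add $t_{ij}\gamma t_{jl}^{-1}t_{ij}^{-1}$ to $H_i$ for each $\gamma$ in a core of $T_{jl}$ at $(j,l)$. Then insert a core of $H_it_{ij}t_{jl}$ at $(i,l)$.

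The element added in (T) moves $x_i$ by at most $4\cdot2R$, so (3) is preserved.

**Lemma 3.** *If (S) and (T) change nothing, then knowing is reflexive and symmetric. Moreover, if $u$ knows $v$, $v$ knows $w$, and $d(u,w)\le R$, then $u$ knows $w$.*

*Proof.* Reflexivity holds from the start. Symmetry is the core property for $A=T_{ij}$ and $X=T_{ji}^{-1}$.

For the last assertion, take $u=(1,i)$, $v=(\gamma,j)$ and $w=(\gamma\gamma',l)$. The coset $t_{ij}^{-1}H_it_{ij}t_{jl}$ contains a core of $T_{jl}$, so it contains $\gamma'$. Hence $\gamma\gamma'\in H_it_{ij}\gamma'=H_it_{ij}t_{jl}$. The set $T_{il}$ contains a core of this coset, so it contains $\gamma\gamma'$. ∎

**Lemma 4.** *If $\Gamma$ is $\delta$-discrete, every update of the table succeeds in polynomial time, and the table changes at most $N^2+O(Nb)$ times.*

*Proof.* By (3), $H_i$ lies in the elementary group $E_i$ generated by the elements that move $x_i$ by at most $\mu$. Call these elements short. By (1) there are at most $M=e^{O(b)}$ of them.

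Write $E_i$ in normal form. By (2), the short elements of $C$ are powers $c^m$ with $|m|\le M$, and any two short elements of $C\sigma$ differ by such a power. Once $H_i$ has more than two elements, it therefore contains a nontrivial such power, and has index at most $2M$ in $E_i$. Each later enlargement at least halves the index. So $H_i$ changes $O(b)$ times. Each $t_{ij}$ is set only once.

If the cyclic part of $H_i$ is nontrivial, it has a nontrivial element moving $x_i$ by at most $2\mu$. By (2), its normal-form generator satisfies the same bound. The stored involution is short. Thus all stored elements move $o$ by $O(b)$, and Lemma 1 applies. ∎

### 3.2 A locally planar graph

Assume that (S) and (T) change nothing. We first remove repeated positions.

Call $i$ **singular** if a nontrivial element of $H_i$ fixes $x_i$. Scan the nonsingular indices in order. Select $i$ unless $(1,i)$ knows a vertex with the same position and a previously selected index. Both tests need only windows, by Lemma 2(1). Let $U\subset V$ be the set of vertices with selected indices. It has two properties.

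**(U1)** Distinct vertices of $U$ that know each other have distinct positions.

**(U2)** Every vertex of $V$ knows a vertex of $U$ at distance at most $2r$.

Property (U1) holds by construction. For (U2), it suffices to find a nonsingular index in each of our non-collinear triples. Suppose $\sigma\in H_j$ fixes $x_j$, and $d(x_i,x_j)\le r$. Lemma 3, applied to $(1,i),(1,j),(\sigma,j)$, gives $\sigma\in T_{ij}=H_i$. If all three indices of a triple were singular, $H_i$ would thus have three non-collinear elliptic fixed points. An elementary group cannot.

Write $\Delta(u,v)$ for the closed disc with diameter $[u,v]$. Define a $\Gamma$-invariant graph $G$ on $U$ as follows. Join distinct $u,v$ if they know each other, $d(u,v)\le5r$, and no third vertex of $U$ known to $u$ lies in $\Delta(u,v)$. This condition is symmetric by Lemma 3. Draw each edge as a geodesic segment.

Besides invariance, we use only two properties of $G$.

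**(G1)** If $uv$ is an edge, then $u$ knows $v$, $d(u,v)\le6r$, and no third vertex of $U$ known to $u$ lies in $\Delta(u,v)$.

**(G2)** Suppose distinct $u,v\in U$ know each other, $d(u,v)\le5r$, and $uv$ is not an edge. Then some $w\in U$ known to both satisfies $d(u,w)<d(u,v)$ and $d(w,v)<d(u,v)$.

Property (G2) follows from (U1) and Lemma 3.

**Lemma 5.**

1. *$G$ is connected.*
2. *Two distinct edges whose endpoints all know each other can meet only at a common endpoint.*
3. *Every vertex has $O(N)$ neighbours. The neighbours of $(1,i)$ can be found in polynomial time.*

*Proof.* (1) By (4), (U2) and Lemma 3, $U$ is connected by known pairs at distance at most $5r$. Known pairs realize only finitely many distances. By induction on the distance, using (G2), each such pair is joined by a path in $G$.

(2) Let the edges be $uv$ and $u'v'$. By (U1) and (G1), distinct endpoints have distinct positions, and no endpoint lies in the interior of the other edge. It remains to exclude a transverse crossing.

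In the hyperboloid model, a crossing gives $\lambda u+\kappa v=\lambda'u'+\kappa'v'$ with positive coefficients. By symmetry assume $\lambda+\kappa\le\lambda'+\kappa'$. The disc $\Delta(u,v)$ has the form $\{F\le1\}$, where $F$ is linear and $F(u)=F(v)=1$. Hence $\lambda'F(u')+\kappa'F(v')\le\lambda'+\kappa'$. So $u'$ or $v'$ lies in $\Delta(u,v)$, contrary to (G1).

(3) Let $u=(1,i)$ and $v=(\alpha,j)$ satisfy the conditions in (G1), and let $z$ be their midpoint. We claim that $\alpha\in W(T_{ij};x_i,x_j)$. Let $C$ be the cyclic part of $H_i$; we may assume $C\ne1$.

Any vertex of $Cu\cup Cv$ lying in $\Delta(u,v)$ is known to $u$, so it equals $u$ or $v$. Consequently $u$ and $v$ are closest to $z$ in their $C$-orbits, and neither is at the centre of $C$. If $z$ is the centre, then $Cu\subset\{u,v\}$, so $|C|=2$ and the window is the whole coset. Otherwise Lemma 2(2) proves the claim.

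This leaves $O(N)$ candidates for $v$. By Lemma 2(1), each can be tested using the windows $W(T_{il};z,x_l)$. ∎

### 3.3 Face walks

By Lemmas 3 and 5(2), the edges at a vertex leave it in distinct directions.

A **dart** is an oriented edge. The successor of the dart $(u,v)$ is $(v,w)$, where $w$ is the next neighbour of $v$ clockwise after $u$. This defines a $\Gamma$-equivariant permutation of the darts. Its orbits are the **face walks**. In a plane graph, such a walk follows the boundary of the face on its left. We do not yet know that $G$ is embedded.

The group $\Gamma$ acts freely on darts, with $O(N^2)$ orbits. Follow a face walk $v_0,v_1,\dots$ from a dart based at some $(1,i)$, until the $\Gamma$-orbit of that dart first recurs. This takes $\nu=O(N^2)$ steps and gives $h\in\Gamma$ with
$$v_{m+\nu}=hv_m\qquad\text{for all }m\in\mathbb Z.$$
The stabilizer of the walk is $\langle h\rangle$. The third rule is the following.

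**(F)** For one face walk from each $\Gamma$-orbit, put $\langle h\rangle$ in normal form. For all $0\le m,m'<\nu$, with $v_m=(\alpha,i)$ and $v_{m'}=(\beta,j)$, insert at $(i,j)$ a core of the coset $\alpha^{-1}\langle h\rangle\beta$.

The elements $\alpha,\beta,h$ move $o$ by $O(b+N^2)$, so this takes polynomial time. If (F) changes nothing, the core property gives:
$$\text{two vertices of one face walk at distance at most }R\text{ know each other.}\tag{5}$$

The complete algorithm is now as follows.

1. Initialize the table.
2. Apply (S) and (T) until they change nothing.
3. Build $G$ and apply (F). As soon as the table changes, return to step 2.
4. Accept.

If a call to Lemma 1 returns nothing, the algorithm does not accept.

## 4. The final table is complete

**Proposition 6.** *Suppose the algorithm accepts. Then $G$ is embedded in $\mathbb H$ as a locally finite plane graph, whose faces correspond bijectively to its face walks. Any two vertices of $V$ at distance at most $r$ know each other.*

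*Proof.* We do not assume that $\Gamma$ is discrete. We do know that every $H_i$ and every $\langle h\rangle$ is discrete, since each has been put in normal form. If $G$ has no edges, it is a single vertex, with one face and a constant face walk, and only the last paragraph of the proof is needed.

*Step 1: each face boundary is embedded.* Let $K$ be the subgraph traversed by a face walk. If two edges of $K$ meet in $\mathbb H$, their endpoints are within $12r$ of each other, so they know each other by (5). By (U1) and Lemma 5(2), $K$ is embedded. It is locally finite in $\mathbb H$, because it has finitely many edges modulo the discrete group $\langle h\rangle$.

Successive darts of the walk in $G$ are also successive in $K$. So the walk is a face walk of the plane graph $K$. Pushing it slightly to its left gives a boundary component of a thin regular neighbourhood of $K$. This is a Jordan curve if $h$ has finite order, and a properly embedded line otherwise. There are finitely many orbits of walks, and each is periodic under its $h$. Hence one thickness works for all of them.

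*Step 2: the whole graph is embedded.* Thicken $G$ to an abstract ribbon surface $\Sigma_0$, with a disc for each vertex and a band for each edge, attached in the given cyclic orders. The drawing of $G$ extends to a $\Gamma$-equivariant immersion $\varphi:\Sigma_0\to\mathbb H$. The boundary components of $\Sigma_0$ correspond to the face walks. For a thin enough ribbon, $\varphi$ maps each of them homeomorphically onto a curve from Step 1.

Each such curve bounds two closed regions of $\mathbb H$. Glue to the boundary component a copy of the region on the side away from the ribbon, and call this copy a cap. We obtain a connected surface $\Sigma$ without boundary and a local homeomorphism $\varphi:\Sigma\to\mathbb H$. Give $\Sigma$ the pulled-back metric.

The group $\Gamma$ acts on $\Sigma$ by isometries, and $\Sigma_0$ is covered by the translates of a compact set. So for some $\eta>0$, all closed $\eta$-balls centred in $\Sigma_0$ are compact. Any closed ball of radius $\eta/2$ in $\Sigma$ either lies in one of these balls, or misses $\Sigma_0$ and is a ball of $\mathbb H$ inside a cap. In both cases it is compact. Thus $\Sigma$ is complete.

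A local isometry from a complete connected surface to $\mathbb H$ is a covering map. Since $\mathbb H$ is simply connected, $\varphi$ is a homeomorphism. So $G$ is embedded and locally finite. Each face consists of one cap and the adjacent collar, and is bounded by one face walk.

*Step 3: nearby vertices know each other.* Let $u,v\in U$ with $d(u,v)\le5r$. Follow the segment $[u,v]$. List in order the vertices it meets and one endpoint of each edge it meets. This gives a finite sequence $u=w_0,\dots,w_m=v$ in which consecutive terms lie on a common face walk.

All terms lie within $6r$ of the segment, hence within $17r\le R$ of each other. Consecutive terms know each other by (5). By Lemma 3 and induction, $u$ knows every term, including $v$.

Finally, let $u,v\in V$ with $d(u,v)\le r$. By (U2) they know vertices $u',v'\in U$ with $d(u',v')\le5r$. These know each other, so $u$ knows $v$ by Lemma 3. ∎

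**Proof of Theorem A.** If $\Gamma$ is $\delta$-discrete, each pass through the rules takes polynomial time, and Lemma 4 bounds the number of passes. So the algorithm accepts in polynomial time.

Conversely, suppose it accepts. By Proposition 6, $T_{ij}$ contains every $\gamma\in\Gamma$ with $d(x_i,\gamma x_j)\le r$. This proves part 2. In particular, all elements moving $o$ by at most $r$ lie in the discrete group $T_{11}=H_1$. So $\Gamma$ is discrete, which completes part 1.

For part 3, use the points $fo$ and $o$. Then $f\in\Gamma$ if and only if $f\in A(fo,o)$. To test whether $f$ lies in a coset $C\gamma$, choose $y$ such that $\gamma y$ is not the centre, and look for $f$ in $W(C\gamma;fy,y)$. Every element of the table or of a window is obtained from the $a_s$ by products and inversions. Recording these gives the straight-line programs. ∎

## 5. Closed surfaces: proof of Theorem B

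**Lemma 7.** *If $\Gamma$ is a surface group of genus $g$, then $2g\le k$, $\operatorname{sys}(S)\ge e^{-L}$ and $\operatorname{diam}(S)=O(kL)$. Moreover, $\Gamma$ is $\delta$-discrete for $\delta=e^{-2L}/6$.*

*Proof.* The segments $[o,a_so]$ project to loops that generate $H_1(S)$, so $2g\le k$. The union of these loops has diameter at most $L$. It meets every essential simple closed curve, because loops in one component of the complement of such a curve cannot generate $H_1(S)$.

By the collar theorem [Bu, Theorem 4.1.1], a systole of length $\ell$ has an embedded collar of half-width $w=\operatorname{arcsinh}(1/\sinh(\ell/2))$. Our loops meet both the systole and the boundary of its collar, so $w\le L$. Hence $\sinh(\ell/2)\ge2e^{-L}$, which implies $\ell\ge e^{-L}$. For $\gamma\ne1$ we get
$$\|\gamma\pm I\|\ge\frac{|\operatorname{tr}\gamma|-2}{\sqrt2}\ge\frac{\ell^2}{4\sqrt2}\ge\frac{e^{-2L}}6.$$

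The thick part of $S$ is covered by $O(g)$ unit balls, by an area count. The rest consists of at most $3g-3$ collars [Bu, Theorem 4.1.6], each of diameter $O(L)$. This bounds the diameter. ∎

### 5.1 Recognition

Run the algorithm for the time allowed by $\delta=e^{-2L}/6$. If it does not accept, $\Gamma$ is not a surface group, by Lemma 7. If it accepts, we claim that $\Gamma$ is a surface group exactly when:

* $\Gamma\ne1$;
* no element of $\Gamma$ reverses an edge of $G$;
* $h=1$ for every face walk.

These conditions can be read from the computed graph.

Suppose $\Gamma$ is a surface group. An element reversing an edge would have order two. If some $h\ne1$, it is hyperbolic, and its walk stays within bounded distance of its axis. The corresponding face then contains arbitrarily large discs with no vertex, contradicting cocompactness.

Conversely, suppose the conditions hold. Then every face walk is closed. An unbounded face would be the only one, and hence $\Gamma$-invariant, although its stabilizer is trivial. So all faces are bounded. The group permutes vertices, edges and faces freely, with finitely many orbits. It is therefore a surface group.

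### 5.2 Voronoi diagrams and Delaunay triangulations

Let $p_1,\dots,p_n$ be the given lifts. Theorem A detects points in the same orbit, so we may assume their orbits are distinct. Let $D_i$ be the Voronoi cell of $p_i$ in $\bigcup_j\Gamma p_j$, and put
$$D_i(\rho)=D_i\cap B(p_i,\rho),$$
where balls are closed.

By Euler's formula, $D_i$ has $O(n+g)$ sides. It lies in $B(p_i,\operatorname{diam}S)$. So its perimeter is $O((n+k)kL)$, and the same bound holds for its convex subset $D_i(\rho)$.

Put $s=r/4$. Starting from $D_i(0)=\{p_i\}$, we compute all the $D_i(\rho+s)$ from the $D_i(\rho)$. After $O(kL)$ stages we have the cells $D_i$.

At each stage, choose a set $Y_i$ of $O((n+k)kL)$ points that is $s$-dense in $\partial D_i(\rho)$. Apply Theorem A to all these points, and put
$$F_{ij}=\bigcup_{y\in Y_i,\ y'\in Y_j}W\big(A(y,y');p_i,p_j\big).$$
These sets have polynomial size.

*Claim. Suppose $\gamma p_j\ne p_i$ and some $z\in D_i\cap\gamma D_j$ satisfies $d(z,p_i)\le\rho+s$. Then $\gamma\in F_{ij}$.*

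The point $z$ lies on $\partial D_i$. Moving it towards $p_i$ by at most $s$ gives a point of $\partial D_i(\rho)$. So $z$ is within $2s$ of some $y\in Y_i$. Likewise, $\gamma^{-1}z$ is within $2s$ of some $y'\in Y_j$. Hence $d(y,\gamma y')\le r$, and $A(y,y')=C\gamma$ for a cyclic group $C\le\Gamma$.

Since $z\in D_i\cap\gamma D_j$, the points $p_i$ and $\gamma p_j$ are closest to $z$ in their $C$-orbits. Lemma 2(2) proves the claim.

It follows that $D_i(\rho+s)$ is the intersection of $B(p_i,\rho+s)$ with the half-planes
$$\{x:\ d(x,p_i)\le d(x,\gamma p_j)\},\qquad\gamma\in F_{ij},\quad \gamma p_j\ne p_i.$$
Indeed, if a point $x$ of the ball is outside $D_i$, then $[p_i,x]$ leaves $D_i$ through a side whose half-plane excludes $x$. The claim puts that half-plane on the list.

In the Klein model centred at $p_i$, this is an intersection of Euclidean half-planes and a disc, so it can be computed in polynomial time.

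At the end, each side of $D_i$ carries its label $(j,\gamma)$. The labels give the side pairings and, in cyclic order, the Delaunay edges $[p_i,\gamma p_j]$. The Delaunay faces are convex polygons, which we triangulate by diagonals. This proves part 1.

### 5.3 The systole

Cut a Dirichlet domain into $O(g)$ triangles. Every point of a hyperbolic triangle is within distance $1$ of its boundary. By sampling neighbourhoods of their sides, we obtain a set $Z\subset\mathbb H$ of polynomial size whose projection is $r/4$-dense in $S$.

We have $\operatorname{sys}(S)\le2\log(4g-2)$ [Bu, §5.2]. So we can choose $\rho=\log k+O(1)$ with $2\rho\ge\operatorname{sys}(S)+r$. For each $z\in Z$, take an $r/8$-dense set $Y_z$ in $B(z,\rho)$ that contains $z$ and has $O(e^\rho)=O(k)$ points. Apply Theorem A to these points.

If $d(z,\gamma z)\le2\rho$ and $m$ is the midpoint of $[z,\gamma z]$, then both $m$ and $\gamma^{-1}m$ lie in $B(z,\rho)$. Therefore
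$$d(z,\gamma z)\le2\rho\quad\Longrightarrow\quad d(y,\gamma y')\le r/4\ \text{ for some }y,y'\in Y_z.\tag{6}$$

We claim that one of the windows $W(A(y,y');y,y')$ contains an element realizing the systole. Take such an element $\gamma$, conjugated so that its axis passes within $r/4$ of some $z\in Z$. Then $d(z,\gamma z)\le\operatorname{sys}(S)+r/2$.

* If $\operatorname{sys}(S)>r/2$, take $y,y'$ from (6). No other element of $\Gamma$ moves $y'$ to within $r/4$ of $y$. So $\gamma$ is in the window, by Lemma 2(1).
* If $\operatorname{sys}(S)\le r/2$, then $\gamma\in A(z,z)$. This coset contains $1$, so it is a cyclic group $\langle c\rangle$. Since $\gamma$ is primitive, $\gamma=c^{\pm1}$, which lies in the window for $(z,z)$.

So the systole is the least value of $2\operatorname{arccosh}(|\operatorname{tr}\gamma|/2)$ over the nontrivial elements of these windows. This proves part 2.

Parts 1 and 2 also give the dummy points of [EITV] on every closed surface. Following their refinement algorithm, repeatedly add a Voronoi vertex at distance at least $\operatorname{sys}(S)/4$ from the current points. The total time is polynomial in $k$, $L$ and the number of points produced.

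### 5.4 Isometries

Call $z$ **$s$-thick** if every nontrivial element of $\Gamma$ moves it by more than $s$. For $s\le r$, this can be tested in the window of $A(z,z)$. Put
$$E(z,\rho)=\{\gamma\in\Gamma: d(z,\gamma z)\le2\rho\}.$$

If $z$ is $r/2$-thick and $\rho=\log k+O(1)$, packing gives $|E(z,\rho)|=O(k^2)$. This set can be listed in polynomial time. By (6), it lies in polynomially many cosets $A(y,y')$. By (2), its elements in each coset form an interval of exponents, which we list outwards from the window for $(z,z)$.

The thin part of $S$ is a disjoint union of annuli, so some point is $2r$-thick. Hence some $z\in Z$ is $r$-thick. Fix such a $z$.

We show that $E(z,\rho)$ contains two non-commuting elements for some $\rho=\log k+O(1)$. Suppose its elements commute. They then lie in a cyclic group $C\le\Gamma$, and the Dirichlet domains of $C$ and $\Gamma$ at $z$ agree inside $B(z,\rho)$.

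The domain of $C$ is the complement of at most two half-planes, each at distance more than $r/2$ from $z$. So it contains sectors at $z$ of total angle at least an absolute constant $\theta>0$. Comparing areas gives $\theta(\cosh\rho-1)\le4\pi(g-1)$, which fails for a suitable $\rho=\log k+O(1)$.

Fix non-commuting $\alpha,\beta\in E(z,\rho)$. Use primes for the data of $S'$. Every isometry $S\to S'$ has a lift $f\in\operatorname{Isom}(\mathbb H)=\mathrm{PGL}_2(\mathbb R)$ with $d(fz,z')\le r/4$ for some $z'\in Z'$. Then $z'$ is $r/2$-thick, and both $f\alpha f^{-1}$ and $f\beta f^{-1}$ lie in $E'(z',\rho+r)$.

We therefore run through all $r/2$-thick $z'\in Z'$ and all pairs $\alpha',\beta'\in E'(z',\rho+r)$. Using matrices of positive trace, we solve the linear system
$$f\alpha=\alpha'f,\qquad f\beta=\beta'f.$$
Non-commuting elements of a surface group have no common eigenvector. By Schur's lemma, a nonzero solution is invertible and unique up to scale.

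Keep a solution if $d(fz,z')\le r/4$ and $f\Gamma f^{-1}=\Gamma'$. The second condition takes $2k$ membership tests. Two solutions $f_1,f_2$ give the same isometry exactly when $f_1f_2^{-1}\in\Gamma'$, which is one more test. This proves part 3 and completes Theorem B. ∎

## 6. Bit complexity: proof of Theorem C

We run the algorithms of Sections 3, 5.2 (with the single point $o$) and 5.3 using approximate arithmetic. By Lemma 7, we may take $b$ polynomial in the input length. Call a quantity *computable* if it can be found to $p$ bits in time $\operatorname{poly}(b,p)$.

**Group elements.** Store them as straight-line programs. The algorithms perform polynomially many products and inversions, and we check that every intermediate result moves $o$ by at most $\operatorname{poly}(b)$.

This was shown above for table entries and face walks. The remaining elements come from powers formed in Euclid's algorithm and in window searches. These powers have polynomially bounded translation length, and share an axis with an input $\gamma$ of the procedure. That axis is at polynomial distance from $o$, because
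$$\sinh\tfrac12d(o,\gamma o)=\cosh d(o,\text{axis})\,\sinh\tfrac12\ell(\gamma)$$
and the translation length $\ell(\gamma)$ is at least $e^{-L}$.

So all matrix entries are at most $2^{\operatorname{poly}(b)}$, and each operation multiplies the absolute error by at most $2^{\operatorname{poly}(b)}$. Hence all matrices that occur are computable. We choose the points $x_i$ and all sample points with rational coordinates of polynomial length. It remains to make every decision with polynomial precision.

**Equality and Euclid's algorithm.** Equality in $\Gamma$ is decided exactly, by $\delta$-discreteness. The parameters compared in Lemma 1 are integer multiples of a translation length, which is at least $e^{-L}$. So they are also compared exactly.

**Windows and cores.** Compute $\tau(\gamma y)-\tau(x)$ to within $1$. This gives a subset of the coset, of bounded size, that contains the window. All our arguments remain valid for such a subset. The gap between $R$ and $2R$ lets us choose a core from approximate distances.

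**The set $U$.** There are no singular indices. Discard $i$ if $(1,i)$ knows a vertex with a previously selected index at distance at most $r/2$. Select $i$ if there is none within distance $r$. In the remaining cases either choice is allowed.

Then (U1) and (U2) hold. Moreover, distinct vertices of $U$ that know each other are at distance at least $\min(r/2,e^{-L})$. So they satisfy
$$\psi(u,v):=\cosh d(u,v)-1\ge\eta$$
for a known $\eta=e^{-O(b)}$.

**Edges.** For a candidate neighbour $v$ of $u$, put
$$Q(w)=\psi(u,w)+\psi(w,v)-\psi(u,v).$$
In the hyperboloid model one sees that the sublevel sets of $Q$ are balls about the midpoint of $[u,v]$, and that $\{Q\le0\}=\Delta(u,v)$. So windows suffice for the following test, in which $w$ ranges over the third vertices of $U$ known to $u$.

* Accept $v$ if $d(u,v)\le5r$ and every $Q(w)>\eta/2$.
* Refuse $v$ if $d(u,v)>6r$ or some $Q(w)\le\eta/4$.
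* Otherwise, make either choice.

Perform the test at the vertices $(1,i)$, extend it by $\Gamma$, and keep the edges accepted from both ends. Property (G1) is immediate.

For (G2), let $u,v$ be a known pair at distance at most $5r$ that is not an edge. At one end, say $u$, it was either refused or not a candidate. In both cases $u$ knows a third vertex $w$ with $Q(w)\le\eta/2$; in the second case this follows from the proof of Lemma 5(3). Since $\psi(u,w)\ge\eta$, we get $\psi(w,v)<\psi(u,v)$. So $v$ knows $w$, by Lemma 3. Then $\psi(w,v)\ge\eta$ gives $\psi(u,w)<\psi(u,v)$, as required.

**Cyclic orders.** Let $uv$ and $uw$ be distinct edges with $d(u,w)\le d(u,v)$. Then $Q(w)>\eta/4$, whereas $Q\le0$ on $[u,v]$. The function $Q$ has a bounded Lipschitz constant on $B(u,6r)$. So the angle between the two edges is $\Omega(\eta)$, and the cyclic orders are determined exactly.

These are all the decisions made in Section 3.

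**The Dirichlet domain.** At each stage of Section 5.2, $D(\rho)$ is given as the intersection of $B(o,\rho)$ with a polynomial list of half-planes. We need only sample its boundary, and do not need to know which half-planes contribute sides.

For $\rho>0$, in the Klein model centred at $o$, this region is
$$\Big\{w:\ \max\Big(\frac{|w|}{\tanh\rho},\ \max_\gamma\,\langle n_\gamma,w\rangle\Big)\le1\Big\}.$$
The vectors $n_\gamma$ are computable, because every bisector is at distance at least $e^{-L}/2$ from $o$. The maximum is at least $|w|$, so a small absolute error in the data changes it by a small relative error. On $B(o,\rho)$, the Euclidean and hyperbolic metrics differ by a factor $e^{O(\rho)}$.

Rounding to polynomial precision and shrinking slightly therefore gives a convex region inside $D(\rho)$, with rational data, whose boundary is within $r/100$ of $\partial D(\rho)$. Its perimeter is at most that of $D(\rho)$. Sampling its boundary gives the required set $Y$, with the same bound on its size. After $O(kL)$ stages, the claim in Section 5.2 shows that the list contains every side pairing.

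**The systole.** The final approximate domain suffices to construct the set $Z$ of Section 5.3. That section gives a polynomial list of nontrivial elements, one of which realizes the systole. Their translation lengths are computable, and so is their minimum. ∎

## 7. Scope

I have not optimized the exponents. The algorithms do not use edge flips, so the worst-case number of Delaunay flips is not settled here. Theorem C assumes that the input generates a surface group; the discreteness and isometry tests are proved polynomial only on the real RAM.
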